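\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\la}{\lambda}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\what}[1]{\widehat{#1}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
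\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Isomorphisms of $W$-algebras from\\[2mm] equivalences of categories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} We prove that all but finitely many of the exceptional $W$-algebras of a given simple Lie algebra are determined up to isomorphism by their modular tensor category and characters. For principal $W$-algebras of simply laced type there are no exceptions. The main step is a characterisation of all $W$-algebras at irrational level, in which the nilpotent orbit is part of the conclusion.

\section{Introduction}

The object of this paper is to show that an exceptional $W$-algebra is, as a rule, determined by its representation theory. The precise statement is Theorem \ref{thm:main} below.

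Let $\g$ be a simple Lie algebra and $f\in\g$ a nilpotent element. Quantised Drinfeld-Sokolov reduction at level $k$ produces a vertex algebra $W^k(\g,f)$ \cite{FF,KRW}. If $k=-h^\vee+p/u$ is admissible and $f$ lies in a certain orbit $\mathbb{O}_u$, then its simple quotient is lisse \cite{Ar1} and rational \cite{Ar2,AE,Mc}. These simple quotients are the exceptional $W$-algebras.

Starting from coincidences of fusion rules, van Ekeren and Nakatsuka \cite{EN} found three isomorphisms between exceptional $W$-algebras of different types. Their proofs compare characters and then solve the Jacobi identities for the operator products. This computation grows quickly, and a fourth isomorphism had to be left as a conjecture. One would like to know whether agreement of the representation theories is already enough. For vertex algebras in general it is not: as is pointed out in \cite{ABEY}, the Niemeier lattices $E_6^4$ and $A_{11}D_7E_6$ give nonisomorphic vertex algebras with trivial module category and the same character.

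For an exceptional $W$-algebra $W$, let $W_\Z$ be the subalgebra spanned by the vectors of integer weight. It is all of $W$ if $f$ is even, and it is always strongly rational \cite{Mc}. Write $\chi_M=\Tr_Mq^{L_0}$. We call $W$ \emph{recognisable} if the following holds. Whenever $V$ is a strongly rational vertex algebra and
\[
\Psi:W_\Z\text{-mod}\longrightarrow V\text{-mod}
\]
is a braided tensor equivalence with $\chi_{\Psi(M)}=\chi_M$ for all $M$, there is an isomorphism of graded vertex algebras $V\cong W_\Z$. Nothing is assumed here about generators or operator products of $V$.

\begin{thm}\label{thm:main}
Let $\g$ be a simple Lie algebra.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item All but finitely many of the exceptional $W$-algebras of $\g$ are recognisable.
\item If $\g$ is simply laced, then every principal exceptional $W$-algebra of $\g$ is recognisable.
\end{enumerate}
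\end{thm}

Part (1) covers all types and all the orbits $\mathbb{O}_u$. Our proof gives no bound for the finite set, and we do not know whether it is ever nonempty. In particular we do not claim to recover the isomorphisms of \cite{EN}, which occur at small $p$ and involve algebras that are not simply laced.

Part (1) is deduced from a theorem at irrational level. Let $k\notin\Q$ and put $k^*=-k-2h^\vee$. Let $Q_+$ be the set of dominant weights in the root lattice. For $\la\in Q_+$ let $E_\la$ be the irreducible $\g$-module of highest weight $\la$, let $\la^*$ be the highest weight of its dual, and let $\V_\la$ be the Weyl module of level $k^*$ induced from it. Fix a dominant $x\in\h$ such that $\la^*(x)=\la(x)\in\frac12\Z$ for all $\la\in Q_+$. Let $\n$ be the sum of the positive eigenspaces of $\ad x$.

\begin{thm}\label{thm:generic}
Let $A$ be a simple conformal vertex algebra which contains $V^{k^*}(\g)$, with currents of weight $1$, and let $V$ be the commutant of the currents. Suppose that
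\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $A=\bigoplus_{\la\in Q_+}A^\la$, where $A^\la$ is a direct sum of copies of $\V_\la$;
\item the weights of $A^\la$ are at least $-\la(x)$, and the subspace $R^\la\subset A^\la$ of weight $-\la(x)$ is a sum of $\dim E_\la^{\n}$ copies of $E_\la$;
\item writing $\ev{a}\vac$ for the component of $a\in A$ in $R^0=\C\vac$, the pairing
\[
R^{\la^*}\times R^\la\to\C,\qquad(a,b)\mapsto\ev{a_{(-2\la(x)-1)}b}
\]
is nondegenerate for every $\la$.
\end{enumerate}
Then there is an $\sll_2$-triple $\{e,2x,f\}$ in $\g$, and an isomorphism of graded vertex algebras
\[
V\cong W^k(\g,f)\otimes C
\]
for some vertex algebra $C$.
\end{thm}

Every $W^k(\g,f)$ with $k\notin\Q$ arises in this way, so the theorem characterises the $W$-algebras. Condition (A3) holds whenever $A$ has a nondegenerate invariant form. To explain the other two, recall that the $\V_\la$ span a braided tensor category of quantum group modules \cite{KL}. If a simple self-dual vertex algebra $V$ has modules $M_\la$ spanning the reversed category, then $\bigoplus M_\la\otimes\V_\la$ is a vertex algebra \cite{CKM2}. Condition (A2) says that $M_\la$ has conformal dimension
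\[
\frac{(\la,\la+2\rho)}{2(k+h^\vee)}-\la(x)
\]
and prescribes the dimension of its lowest component. Thus the category and the leading terms of the characters force $2x$ to be the weighted Dynkin diagram of a nilpotent orbit, and force the corresponding $W$-algebra to split off from $V$.

The uniqueness theorems for $W$-algebras known to us start from a generating type and constrain the operator products; see \cite{Lin}, \cite{ACGY} and \cite{EN}. The opposite problem, of computing the tensor category of a given $W$-algebra, is solved at irrational level in simply laced types in \cite{CDN}, and the realisation of fusion categories of type $A$ by vertex algebras is studied in \cite{CGY}. The model for $A$ is Arakawa's equivariant $W$-algebra \cite{Ar3}, see also \cite{Si}. Gluing along a braided category is a technique of \cite{CG,CKM2}.

Our proof of Theorem \ref{thm:generic} is a quantum version of the description of an oper as a connection with a transversal reduction of structure group \cite{BD}. The spaces $R^\la$ turn out to form the ring of functions on $G/N$. We localise $A$ to the big cell, as in the Wakimoto construction, and there the bound on weights imposes the Drinfeld-Sokolov constraints. At rational level only a truncation of $A$ is available, and we pass to an ultraproduct. Part (2) of Theorem \ref{thm:main} is proved differently, using the coset construction of \cite{ACL}.

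\section{Background}

\subsection{Vertex algebras and extensions}\label{sub:va}

We use the notation of \cite{Kac}. Our vertex algebras are purely even, apart from BRST complexes, and are graded by weights in $\frac12\Z$. We allow negative weights and infinite dimensional weight spaces. For subspaces $Y_1,Y_2$ of a vertex algebra $A$ we write $Y_1\cdot Y_2$ for the span of all $a_{(n)}b$ with $a\in Y_1$, $b\in Y_2$ and $n\in\Z$. If $A$ is conformal, the ideal generated by $Y$ is $A\cdot Y$. A vertex algebra is strongly rational if it is simple, self-dual, lisse, rational and $\Z_{\geq0}$-graded, with weight zero part $\C\vac$. Its modules then form a modular tensor category \cite{Hu}.

Let $\Psi:U\text{-mod}\to V\text{-mod}$ be a braided tensor equivalence between strongly rational vertex algebras which preserves characters. Let $U'$ be the universal affine vertex algebra at a level below $-h^\vee$, or the simple one at an admissible level. The ordinary $U'$-modules of finite length form a braided tensor category \cite{KL,Zh,CHY}. The finite sums of modules $M\otimes M'$ over $U\otimes U'$ form the Deligne product of the two categories \cite{CKM2}, and conformal extensions of $U\otimes U'$ lying in it correspond to commutative algebra objects \cite{HKL,CKM1}. Therefore $\Psi$ turns a conformal extension of $U\otimes U'$ into one of $V\otimes U'$,
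\begin{equation}\label{eq:transport}
\bigoplus_iM_i\otimes M_i'\quad\longmapsto\quad\bigoplus_i\Psi(M_i)\otimes M_i',
\end{equation}
and the ideals of the two correspond. We call this \emph{transport} along $\Psi$.

An intertwining operator $M_1\times M_2\to U$ is the same as an invariant pairing of $M_1$ with $M_2$. The pairing is nondegenerate exactly when the morphism $M_1\boxtimes M_2\to U$ is an evaluation map, so nondegeneracy is preserved by $\Psi$.

\subsection{Gradings of simple Lie algebras}

Let $G$ be the adjoint group of $\g$. We identify $\h$ with $\h^*$ by the normalised invariant form. Given $x$ as in the introduction, let $\g=\bigoplus\g_j$ be the grading by $\ad x$. Put $\n=\g_{>0}$, $\n_-=\g_{<0}$ and $\p_-=\g_{\leq0}$, and let $N$, $G_0$, $P_-$ be the connected subgroups corresponding to $\n$, $\g_0$, $\p_-$. The extreme eigenvalues of $x$ on $E_\la$ are $\pm\la(x)$. Their eigenspaces $E_\la^{\n}$ and $E_\la^{\n_-}$ have the same dimension, which we denote by $m_\la$. Note that $m_\la=m_{\la^*}$.

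The following is a standard application of the method of Kempf and Ness \cite{KN}.

\begin{lem}\label{lem:KN}
Let $f\in\g_{-1}$. Suppose that some polynomial on $\g_{-1}$ does not vanish at $f$ and is $G_0$-semi-invariant, of weight a nonzero multiple of $x\neq0$. Then there is an $\sll_2$-triple $\{e,2x,f\}$.
\end{lem}

\begin{proof}
The polynomial is homogeneous of positive degree, and is invariant under the connected reductive group $G_0'$ with Lie algebra $\g_0'=\g_0\cap x^\perp$. So $0\notin\overline{G_0'f}$. Let $y\mapsto y^\dagger$ be the adjoint for a compact form compatible with $\h$, and let $f'\in\overline{G_0'f}$ have minimal norm. Then $([y,f'],f'^\dagger)=0$ for $y\in\g_0'$, while $([x,f'],f'^\dagger)=-\|f'\|^2$. Hence $[f'^\dagger,f']$ is a positive multiple of $x$, and $2x$ and $f'$ belong to an $\sll_2$-triple. It follows that $G_0f'$ is open in $\g_{-1}$. This open set meets $\overline{G_0f}$, so it contains $f$.
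\end{proof}

\subsection{Weyl modules}

Write $U_-=U(t^{-1}\g[t^{-1}])$. A vector in a $\what\g$-module is singular if it is killed by $t\g[t]$. At irrational level the Weyl modules are simple, and every smooth module on which $\g[t]$ acts locally finitely is a direct sum of Weyl modules \cite{KL}.

\begin{lem}\label{lem:prod}
Let $Y_1,Y_2$ be $\g[t]$-stable subspaces of a vertex algebra containing $\g$-currents. Then $Y_1\cdot Y_2$ is $\g[t]$-stable, and
\[
(U_-Y_1)\cdot(U_-Y_2)=U_-(Y_1\cdot Y_2).
\]
If $Y_1$ and $Y_2$ are sums of copies of $E_\la$ and $E_\mu$, then every constituent of $Y_1\cdot Y_2$ occurs in $E_\la\otimes E_\mu$.
\end{lem}

\begin{proof}
The first and last claims, and the inclusion $\supset$, follow from the commutator formula. For $y\in\g$ and $n>0$, the Borcherds identity writes $(y_{-n}a)_{(m)}b$ as a combination of terms $y_{-i}(a_{(l)}b)$ and $a_{(l)}(y_jb)$ with $i>0$ and $j\geq0$. It writes $a_{(m)}(y_{-n}b)$ as a combination of $y_{-n}(a_{(m)}b)$ and terms $(y_ja)_{(l)}b$. The inclusion $\subset$ follows by induction on the total number of creation operators in the two factors.
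\end{proof}

\begin{lem}\label{lem:ninv}
Let $k\notin\Q$. The eigenvalues of $x$ on the $\n_-[t]$-invariants of $\V_\nu$ are at most $-\nu(x)$.
\end{lem}

\begin{proof}
The Shapovalov form is nondegenerate, and the invariants are orthogonal to $\n[t^{-1}]\V_\nu$. By the PBW theorem this subspace and $U(\p_-[t^{-1}])E_\nu^{\n_-}$ span $\V_\nu$. The eigenvalues of $x$ on the latter are at most $-\nu(x)$.
\end{proof}

\subsection{Chiral differential operators}\label{sub:cdo}

Let a Lie algebra $\mathfrak{a}$, with an invariant form as level, act on an affine variety $Y$ by vector fields. The space
\[
\CP(Y)=U(t^{-1}\mathfrak{a}[t^{-1}])\otimes\CO(J_\infty Y)
\]
is a vertex algebra. It is universal among vertex algebras with $\mathfrak{a}$-currents and a multiplicative family of commuting fields $\phi\in\CO(Y)$ satisfying $[y_\la\phi]=y(\phi)$.

For a connected affine algebraic group $H$ with Lie algebra $\mathfrak{a}$, acting on itself by left translations, $\CD_H=\CP(H)$ is the algebra of chiral differential operators. We use the following facts from \cite{AG}.
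\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $\CD_H$ also contains currents for the right translations. Each of the two families of currents generates a universal affine vertex algebra, which is the commutant of the other family.
\item Let $H$ be unipotent, with level zero, and let $M$ be a smooth $\what{\mathfrak{a}}$-module on which $\mathfrak{a}[t]$ acts locally nilpotently. The semi-infinite cohomology of $\CD_H\otimes M$, taken using the right currents, is isomorphic to $M$ as a module over the left currents.
\item (Kashiwara's lemma.) Consider a $\CD_H$-module on which the modes $\phi_{(n)}$, for $\phi\in\CO(H)$ and $n\geq0$, act locally nilpotently, and on which $\mathfrak{a}[t]$ integrates to $H[[t]]$. It is a direct sum of copies of the simple module $\CD_H$.
\end{enumerate}

For $H=G$ we give the left currents level $k^*$, so that the right currents have level $k$. If $k\neq-h^\vee$, the sum of the two Sugawara vectors is a conformal vector. The singular vectors for the left currents form the subspace
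\begin{equation}\label{eq:sing}
\bigoplus_{\la\in Q_+}\V^k_{\la^*}\otimes E_\la\subset\CD_G
\end{equation}
generated from $\CO(G)$ by the right currents. Here $\V^k_\mu$ is the Weyl module of level $k$. In particular $\CD_G=\bigoplus\V^k_{\la^*}\otimes\V_\la$ for $k\notin\Q$.

\subsection{$W$-algebras}\label{sub:W}

Suppose now that $\{e,2x,f\}$ is an $\sll_2$-triple. Let $\CF$ be the quotient of the affine vertex algebra $V(\n)$ by the ideal generated by $y-(f,y)\vac$ for $y\in\g_{\geq1}$. It is a $\beta\gamma$-system on $\g_{1/2}$. The reduction $H_f(M)$ is the degree zero semi-infinite cohomology of $\n((t))$ with coefficients in $M\otimes\CF$, and $W^k(\g,f)=H_f(V^k(\g))$.

The algebra $W^k(\g,f)$ is freely generated by finitely many fields, whose weights do not depend on $k$ and whose operator products are polynomial in $k$ \cite{KW}. Elements of another vertex algebra with the same operator products define a homomorphism from $W^k(\g,f)$ \cite{DSK}. The algebra carries a nonzero invariant form \cite{AE}. The functor $H_f$ is exact on ordinary $V^k(\g)$-modules, and $H_f(\V^k_\la)$ is an ordinary module with lowest component $E_\la^{\n}$, of weight $(\la,\la+2\rho)/2(k+h^\vee)-\la(x)$ \cite{KW,Ar1}.

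The equivariant $W$-algebra is the reduction $\CW=H_f(\CD_G)$ with respect to the right currents. It is simple \cite{Ar3,AM}. For $k\notin\Q$ it satisfies (A1) and (A2), with $V=W^k(\g,f)$ and $\bigoplus R^\la=\CO(G/N)$.

It also satisfies (A3). Indeed the product $\CW^{\la^*}\times\CW^\la\to\CW^0$ is the tensor product of two intertwining operators. One corresponds to the canonical pairing of $\V_{\la^*}$ with $\V_\la$, and the other to an invariant pairing of $H_f(\V^k_\la)$ with $H_f(\V^k_{\la^*})$. A nonzero kernel of the latter would generate a proper ideal of $\CW$. So it is nondegenerate, and hence nondegenerate on lowest components.

\section{$W$-algebras at irrational level}\label{sec:generic}

In this section we prove Theorem \ref{thm:generic}, and $A$ is as in its statement.

\subsection{The algebra of lowest weight vectors}

A graded $\what\g$-submodule $X\subset A^{\oplus m}$ contains the homogeneous isotypic components of its elements. Hence
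\begin{equation}\label{eq:proj}
(a_1,\dots,a_m)\in X\quad\Longrightarrow\quad(\ev{a_1}\vac,\dots,\ev{a_m}\vac)\in X.
\end{equation}

By Lemma \ref{lem:prod}, the space $A^\la\cdot A^\mu$ lies in the sum of those $A^\nu$ for which $E_\nu$ occurs in $E_\la\otimes E_\mu$. For such $\nu$ we have $\nu(x)\leq\la(x)+\mu(x)$. Say that a vector of weight $\Delta$ in $A^\la$ has \emph{depth} $\Delta+\la(x)$, and let $F_d$ be the span of the vectors of depth at most $d$. Then
\begin{equation}\label{eq:depth}
a\in F_d,\ b\in F_{d'}\quad\Longrightarrow\quad a_{(n)}b\in F_{d+d'-n-1}.
\end{equation}
By (A2) we have $F_d=0$ for $d<0$, and $F_0$ is the sum $R$ of the $R^\la$. So the fields $a(z)$ with $a\in R$ commute with one another. The space $R$ is a commutative $G$-algebra under $ab=a_{(-1)}b$, and $(ab)(z)=a(z)b(z)$.

\begin{lem}\label{lem:domain}
$R$ is an integral domain.
\end{lem}

\begin{proof}
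For $G$-submodules $S_1,\dots,S_m$ of $R$, let $[S_1\cdots S_m]$ be the span of the coefficients of the series $a_1(z_1)\cdots a_m(z_m)\vac$ with $a_i\in S_i$. It is $\g[t]$-stable.

Let $S\subset R^\la$ and $S'\subset R^\mu$ be simple submodules. We claim that $SS'\neq0$. By (A3) there are simple submodules $\bar S$ and $\bar S'$ which pair nontrivially with $S$ and $S'$. By \eqref{eq:proj} the vacuum lies in $U_-[S\bar S]$ and in $U_-[S'\bar S']$. By Lemma \ref{lem:prod} it lies in $U_-[S\bar S(S'\bar S')^n]$ for every $n$. The functional $\ev{\cdot}$ kills $t^{-1}\g[t^{-1}]A$, so one of the homogeneous polynomials
\[
\Big\langle a(z)\,\bar a(z')\prod_{i=1}^na_i'(w_i)\,\bar a_i'(w_i')\,\vac\Big\rangle,
\qquad a\in S,\ \bar a\in\bar S,\ a_i'\in S',\ \bar a_i'\in\bar S',
\]
is nonzero.

Now $\ev{a_{(-j-1)}b}$ depends only on the component of $b$ in $A^{\la^*}$ of weight $\la(x)-j$. By (A2) it vanishes for $j>2\la(x)$. So our polynomial has degree at most $2\la(x)$ in $z$. If $SS'=0$, it is divisible by $\prod_i(z-w_i)$. This is impossible for $n>2\la(x)$, and the claim follows.

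Thus, in a finitely generated $G$-stable subalgebra of $R$, a product of nonzero $G$-stable ideals is nonzero. The minimal primes of such a subalgebra are $G$-stable, because $G$ is connected, and some product of them is zero. So one of them is zero.
\end{proof}

\subsection{Localisation}

The next lemma extends to $A$ the localisation familiar from chiral differential operators \cite{MSV}.

\begin{lem}\label{lem:loc}
Let $0\neq b\in R$ and $\beta=b_{(-1)}$. Then $A_b=A[\beta^{-1}]$ is a vertex algebra containing $A$. The elements $r\in R[b^{-1}]$ define a multiplicative family of commuting fields in $A_b$, and $[y_\la r]=y(r)$ for $y\in\g$.
\end{lem}

\begin{proof}
By \eqref{eq:depth} and the commutator formula, $[\beta,a_{(n)}]$ is a sum of modes of vectors of smaller depth than $a$. So $\ad\beta$ acts nilpotently on the modes of $a$, and the Ore localisation $A_b$ is an $A$-module. The kernel of $A\to A_b$ is an ideal. It does not contain $\vac$, by Lemma \ref{lem:domain}, so it is zero.

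For $n\in\Z$ put
\[
b(z)^n=\sum_{i\geq0}\binom ni\beta^{n-i}(b(z)-\beta)^i.
\]
The modes of $b$ commute, and the coefficient of $z^{-j}$ in $b(z)$ lowers depth by at least $j$. Hence $b(z)^n$ is a field on $A_b$. Each of its coefficients, applied to a fixed vector, has the form $\beta^nv(n)$ with $v$ a polynomial in $n$.

For $n\geq0$ this field is $(b^n)(z)$. So \eqref{eq:depth} gives
\[
(z-w)^d[b(z)^n,a(w)]=0\qquad(a\in F_d,\ d\in\Z_{\geq0}).
\]
On a fixed vector, each coefficient of the left side is again $\beta^n$ times a polynomial in $n$. Hence the identity holds for all $n\in\Z$. In the same way we obtain $b(z)b(z)^{-1}=1$, translation covariance, and the formula for the commutator of $b(z)^{-1}$ with a current.

Finally $\beta^{-1}$ is the constant term of $\sum_{i\geq0}b(z)^{-i-1}b_-(z)^i$, where $b_-(z)$ is the polar part of $b(z)$. So the fields $a(z)$ and $b(z)^{-1}$ generate $A_b$ from $\vac$, and the existence theorem \cite{Kac} applies.
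\end{proof}

\begin{prop}\label{prop:GN}
There is an isomorphism of $G$-algebras $R\cong\CO(G/N)$.
\end{prop}

\begin{proof}
Fix $\la$, put $m=m_\la$, and let $\phi_1,\dots,\phi_m$ be a basis of $\Hom_G(E_\la,R)$. We claim that the $\phi_i$ are linearly independent over the fraction field of $R$.

If not, choose a relation $\sum r_i\phi_i=0$ with as few terms as possible. We may assume $r_1=1$. For $y\in\g$ the relation $\sum y(r_i)\phi_i=0$ is shorter, so the $r_i$ are invariant. Let $b$ be a common denominator. In $A_b$ the modes of the $r_i$ commute with $\what\g$ and with the modes of $R$. So the map
\[
A^{\oplus m}\to A_b,\qquad(a_i)_i\mapsto\sum_i(r_i)_{(-1)}a_i
\]
is $\what\g$-linear, and it kills every vector $(a_{(n)}\phi_i(v))_i$ with $a\in R$ and $v\in E_\la$. By (A3) we can choose $a\in R^{\la^*}$, $v$ and $n$ so that $\ev{a_{(n)}\phi_i(v)}=\delta_{i1}$. By \eqref{eq:proj} the map then kills $(\vac,0,\dots,0)$. This says $r_1=0$, a contradiction.

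It follows that the $G$-map $\phi_1\wedge\dots\wedge\phi_m:\Lambda^mE_\la\to R$ is nonzero. Its image has weight $-m\la(x)$, so it lies in the sum of the $R^\nu$ with $\nu(x)=m\la(x)$. Each such $E_\nu$ contains the eigenvalue $-m\la(x)$ of $x$. The corresponding eigenspace in $\Lambda^mE_\la$ is the line $\Lambda^mE_\la^{\n_-}$. Therefore, for a basis $v_1,\dots,v_m$ of $E_\la^{\n_-}$,
\[
d_\la=\det(\phi_i(v_j))\in R^{\n_-}
\]
is nonzero.

The operator $x-L_0$ defines a nonnegative grading of $R$ with degree zero part $R^{\n_-}$. So the projection $\pi:R\to R^{\n_-}$ is an $N$-invariant homomorphism of algebras. The algebra obtained from $R^{\n_-}$ by inverting all the $d_\la$ is nonzero and countably generated, so it has a character $\xi$. Send $a\in R$ to the function $g\mapsto\xi\pi(g^{-1}a)$. This is a homomorphism of $G$-algebras $R\to\CO(G/N)$. It is injective because $\xi(d_\la)\neq0$ for all $\la$. It is surjective because $E_\la$ has multiplicity $m_\la$ on both sides.
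\end{proof}

From now on we identify $R$ with $\CO(G/N)$. Let $\la_0\in Q_+$ be a positive multiple of $x$. Then $m_{n\la_0}=1$ for all $n\geq0$. Let $s$ span the $\n_-$-invariants of $R^{\la_0}$. As a function on $G$, it is nonzero exactly on the big cell $\mathring G=P_-N$. So $R[s^{-1}]=\CO(\mathring G/N)=\CO(P_-)$. The vertex algebra $A_s$ is graded by weight and filtered by depth.

\begin{lem}\label{lem:inv}
\begin{enumerate}[label=\textup{(\alph*)}]
\item The $\g[t]$-invariants of $A_s$ are $V$.
\item The $\p_-[t]$-invariants of $A_s$ have nonnegative weights, and those of weight zero are multiples of $\vac$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $w=s_{(-1)}^{-m}a$ be invariant, with $a\in F_d$. For $j\geq-1$ the mode $(s^n)_{(j)}$ is a sum of monomials in $n$ modes of $s$, each of total degree at most $0$ in $z$. If such a monomial does not kill $a$, then at most $2d$ of its factors differ from $s_{(-1)}$. So for $n\geq m+2d$ we have $(s^n)_{(j)}w\in A$ for all $j\geq-1$. By skew-symmetry $w_{(j)}s^n\in A$ for all $j\geq-1$.

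The modes of $w$ commute with $\what\g$. Hence $w_{(j)}S\subset A$ for $j\geq-1$, where $S=U(\g)s^n=R^{n\la_0}$. For $b,c\in S$ and $l\in\Z$ we get
\[
w_{(-1)}(b_{(l)}c)=b_{(l)}w_{(-1)}c+\sum_{j\geq0}(-1)^j(w_{(j)}b)_{(l-1-j)}c\in A.
\]
Now $\vac\in U_-(S\cdot S)$ by (A3) and \eqref{eq:proj}. Therefore $w=w_{(-1)}\vac\in A$.

(b) Let $w\neq0$ be $\p_-[t]$-invariant of weight $\Delta$, and choose $n$ so that $a=s_{(-1)}^nw$ lies in $A$. Put $c=n\la_0(x)$. Then $a$ is killed by $\n_-[t]$, has $x$-eigenvalue $-c$, and has weight $\Delta-c$. By Lemma \ref{lem:ninv} it has components only in those $A^\nu$ with $\nu(x)\leq c$. So (A2) gives $\Delta\geq0$. If $\Delta=0$, then $a\in R$. In that case $w$ is a $\p_-$-invariant function on $P_-$, hence constant.
\end{proof}

\subsection{The nilpotent element}\label{sub:nilp}

Consider the following two vertex algebras, formed with the left action of $\g$ at level $k^*$:
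\[
\CP=\CP(\mathring G/N)\ \subset\ \mathring\CD=\CP(\mathring G).
\]
The second is the localisation of $\CD_G$ at $s$, and the first is the commutant in it of the right $\n$-currents. The group $G_0$ acts on both by right translations. We regrade them by subtracting from the usual weight the eigenvalue of $x$ for this action. The left currents keep weight $1$, and $R^\la$ acquires weight $-\la(x)$. By Lemma \ref{lem:loc} and the universal property there is a graded homomorphism
\[
\varphi:\CP\to A_s
\]
which is the identity on currents and on functions.

We have $\mathring G=P_-\times N$. The left $\p_-$-currents and $\CO(P_-)$ generate a copy of $\CD_{P_-}$. The right $\n$-currents and $\CO(N)$ generate a copy of $\CD_N$. These subalgebras commute, and the vector fields involved trivialise the tangent bundle of $\mathring G$. Passing to associated graded algebras shows that $\mathring\CD$ is their tensor product. By (D1) we obtain
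\begin{equation}\label{eq:factor}
\mathring\CD=\CD_{P_-}\otimes\CD_N,\qquad\CP=\CD_{P_-}\otimes V(\n),
\end{equation}
where $V(\n)$ is generated by the left currents $\eta_y$ of $\CD_N$.

The group $G_0$ acts on the factor $N$ by conjugation, so $\eta_y$ has weight $1-j$ for $y\in\g_j$. The vector $\varphi(\eta_y)$ is $\p_-[t]$-invariant. By Lemma \ref{lem:inv}(b) it is zero if $j>1$, and is a multiple of $\vac$ if $j=1$. So there is $f\in\g_{-1}$ such that
\begin{equation}\label{eq:DS}
\varphi(\eta_y)=(f,y)\vac\qquad\text{for all }y\in\g_{\geq1}.
\end{equation}

\begin{lem}\label{lem:triple}
There is an $\sll_2$-triple $\{e,2x,f\}$.
\end{lem}

\begin{proof}
We may assume $x\neq0$. Let $S=R^{\la_0}$ and form $X=U_-(S\cdot S)$ inside $\CP$. This is a direct sum of Weyl modules, and $\varphi(X)$ contains $\vac$ by (A3) and \eqref{eq:proj}. So there is a $\g[t]$-invariant $\omega\in X$ of weight zero with $\varphi(\omega)=\vac$. The right action of $G_0$ fixes the left currents and acts on $S$ by the character $\la_0$. Hence $\omega$ is semi-invariant of weight $2\la_0$.

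By (D1) and \eqref{eq:factor}, $\omega$ lies in the subalgebra generated by $V(\n)$ and the right currents of $\CD_{P_-}$. The latter have weight at least $1$. Let $I\subset\CP$ be the ideal generated by the $\eta_y$ with $y\in\g_{>1}$ and the $T\eta_y$ with $y\in\g_1$. It is $G_0$-stable, and $\varphi(I)=0$. Modulo $I$, the only PBW monomials of weight zero in our subalgebra are the monomials in the central elements $\eta_y$ with $y\in\g_1$.

So $\omega$ is congruent to the image of a polynomial $\delta\in S(\g_1)=\CO(\g_{-1})$. Since $G_0$ is reductive, we may take $\delta$ semi-invariant of weight $2\la_0$. Applying $\varphi$ gives $\delta(f)=1$, and Lemma \ref{lem:KN} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

Let $\CF$ and $\CW$ be attached to $f$ as in Section \ref{sub:W}. By \eqref{eq:DS} the map $\varphi$ factors through $\CD_{P_-}\otimes\CF$.

We compare this with the reduction of $\mathring\CD$. Elements of $\CP$ are cocycles, so there is a homomorphism $\CP\to H_f(\mathring\CD)$. The differential involves only the factor $\CD_N$ of \eqref{eq:factor}. By (D2), the map $V(\n)\to H_f(\CD_N)$ induces an isomorphism $\CF\cong H_f(\CD_N)$. Moreover $s_{(-1)}$ commutes with the differential, so reduction commutes with localisation. Altogether
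\[
\CD_{P_-}\otimes\CF\cong H_f(\mathring\CD)=\CW_s.
\]
Thus $\varphi$ induces a graded homomorphism $\CW_s\to A_s$ which respects the currents.

The modes $\phi_{(n)}$, for $\phi\in\CO(P_-)$ and $n\geq0$, lower depth on $A_s$, and so does $t\p_-[t]$. The group $P_-$ acts algebraically on $A_s$, because it scales $s$. By (D3) we have $A_s=\CD_{P_-}\otimes C'$, where $C'$ is the commutant of $\CD_{P_-}$. The algebra $C'$ contains $\CF$ and has nonnegative weights, by Lemma \ref{lem:inv}(b). The annihilation operators of $\CF$ lower weight, so the Stone-von Neumann theorem gives $C'=\CF\otimes C$, where $C$ is the commutant of $\CF$ in $C'$. Therefore
\[
A_s=\CW_s\otimes C.
\]
Now take $\g[t]$-invariants. Lemma \ref{lem:inv}(a) applies both to $A$ and to $\CW$, and yields $V\cong W^k(\g,f)\otimes C$.\qed

\begin{rem}
The multiplicity in (A2) cannot be left free. Let $\Gamma$ be a nontrivial finite subgroup of a maximal torus, acting on $\CD_G$ by right translations. Then $\CD_G^\Gamma$ has the lowest weights required for $x=0$, but the commutant of its currents is the orbifold $V^k(\g)^\Gamma$.
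\end{rem}

\section{Isomorphisms}

We now prove Theorem \ref{thm:main}. In the first two subsections we fix an $\sll_2$-triple $\{e,2x,f\}$ defined over $\Q$, and $k+h^\vee=p/u$ is positive and in lowest terms.

\subsection{Truncated equivariant $W$-algebras}\label{sub:trunc}

At rational level $\CD_G$ is not a direct sum of Weyl modules. It remains so in a range which grows with $p$. Let $|\la|$ be the height of $\la\in Q_+$, and let $r^\vee$ be the lacing number. The number $c_\la=r^\vee(\la,\la+2\rho)/2$ is a nonnegative integer. Put
\[
\CD^\la=U_-(\V^k_{\la^*}\otimes E_\la)\subset\CD_G,
\]
where $U_-$ acts through the left currents.

\begin{lem}\label{lem:trunc}
Suppose that $p>c_\la$ whenever $|\la|\leq D$. Then for these $\la$ we have $\CD^\la\cong\V^k_{\la^*}\otimes\V_\la$, and the sum of these subspaces is direct. If $|\la|+|\mu|\leq D$, then $\CD^\la\cdot\CD^\mu$ lies in the sum of the $\CD^\nu$ with $|\nu|\leq|\la|+|\mu|$.
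\end{lem}

\begin{proof}
Let $L_0'$ be the Sugawara operator of the left currents. On singular vectors of type $E_\nu$ it acts by $h_\nu=-uc_\nu/r^\vee p$. If $c_\nu$ and $c_{\nu'}$ are both less than $p$, then $h_\nu-h_{\nu'}$ is not a nonzero integer. A singular vector of positive degree and type $E_\nu$ in $\V_\la$ would have $h_\nu-h_\la\in\Z_{>0}$, and hence $c_\nu<c_\la$. So $\V_\la$ is simple for $|\la|\leq D$. This gives the first two claims.

Let $X=\CD^\la\cdot\CD^\mu$. By Lemma \ref{lem:prod}, every constituent $E_\nu$ of $X/t^{-1}\g[t^{-1}]X$ has $|\nu|\leq|\la|+|\mu|$, and $L_0'$ acts on it by $h_\nu$. The operator $L_0'$ is locally finite on $X$, and $X$ has nonnegative weights. So $X$ is generated over $U_-$ by generalised eigenvectors of $L_0'$, each of some such type $E_\nu$ and with eigenvalue $h_\nu$. Consequently no number $h_\nu-n$ with $n\in\Z_{>0}$ is an eigenvalue on $X$, and these generators are singular. By \eqref{eq:sing} they lie in the corresponding $\CD^\nu$.
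\end{proof}

Under the hypothesis of the lemma, introduce a variable $\varepsilon$ of weight zero with $\varepsilon^{D+1}=0$. The sum of the spaces $\varepsilon^n\CD^\la$ with $|\la|\leq n\leq D$ is then a conformal vertex algebra. Applying $H_f$ gives a conformal vertex algebra
\[
\CB=\bigoplus_{|\la|\leq n\leq D}\varepsilon^n\,H_f(\V^k_{\la^*})\otimes\V_\la.
\]
For $2|\la|\leq D$ the pairing (A3) is defined, after forgetting powers of $\varepsilon$. It is a pairing between two fixed subspaces of $\CO(G/N)$, and it is computed by finitely many linear equations with coefficients in $\Q[k]$. So, away from finitely many levels, its entries are rational functions of $k$. It is nondegenerate for irrational $k$, by Section \ref{sub:W}. Hence, for each fixed $\la$, it is nondegenerate at all but finitely many levels.

Let $\CN\subset W^k(\g,f)$ be the maximal ideal and $W$ the simple quotient. By skew-symmetry the ideal of $\CB$ generated by $\CN$ is $\CN\cdot\CB$. So
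\begin{equation}\label{eq:Bbar}
\CB/\CN\cdot\CB=\bigoplus_{|\la|\leq n\leq D}\varepsilon^n\,M_\la\otimes\V_\la,
\qquad M_\la=H_f(\V^k_{\la^*})\big/\CN\cdot H_f(\V^k_{\la^*}).
\end{equation}
This is a conformal extension of $W\otimes V^{k^*}(\g)$, and $M_0=W$. The functional $\ev{\cdot}$ vanishes on $\CN\cdot\CB$. Hence, whenever the pairing (A3) is nondegenerate, the whole lowest component of $H_f(\V^k_{\la^*})$ survives in $M_\la$.

\subsection{Proof of Theorem \ref{thm:main}(1)}

The definition of recognisability makes sense whenever $W_\Z$ is strongly rational. We prove the following statement.

\begin{prop}\label{prop:large}
Given $\g$ and $f$, there is an integer $p_0$ with the following property. Let $k+h^\vee=p/u>0$ with $p\geq p_0$, and let $W$ be the simple quotient of $W^k(\g,f)$. If $W_\Z$ is strongly rational, then $W$ is recognisable.
\end{prop}

\begin{proof}
Suppose not. Then there are levels $k_i$ with $p_i\to\infty$, simple quotients $W_i$, and equivalences $\Psi_i$ to strongly rational vertex algebras $V_i$, such that $\Psi_i$ preserves characters and $V_i\not\cong(W_i)_\Z$. Each value occurs only finitely often among the $k_i$. So we can choose $D_i\to\infty$ such that Lemma \ref{lem:trunc} applies at level $k_i$, and the pairing (A3) is nondegenerate for $2|\la|\leq D_i$.

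The algebra \eqref{eq:Bbar} is a finite sum of tensor products of simple modules over $(W_i)_\Z$ and $V^{k_i^*}(\g)$. Transport it along $\Psi_i$ as in \eqref{eq:transport}, and put
\[
A_i^\la=\Psi_i(M_\la)\otimes\V_\la\qquad(|\la|\leq D_i).
\]
Multiplication by $\varepsilon$ is a morphism in the tensor category, so it is still the obvious inclusion after transport. Forgetting $\varepsilon$, we obtain products
\[
A_i^\la\times A_i^\mu\to\bigoplus_{|\nu|\leq|\la|+|\mu|}A_i^\nu\qquad(|\la|+|\mu|\leq D_i).
\]
They satisfy the vertex algebra axioms on vectors of total height at most $D_i$. The commutant of the currents is the vertex algebra $\widetilde V_i=\Psi_i(W_i)$. It has the same character as $W_i$, and its integer weight part is $V_i$.

Let $2|\la|\leq D_i$. Since $\Psi_i$ preserves characters, $A_i^\la$ satisfies (A2). It also satisfies (A3). To see this, let $M_\la^\circ$ be the sum of the simple $(W_i)_\Z$-summands of $M_\la$ of least conformal dimension. As in Section \ref{sub:W}, the product gives an invariant pairing of $M_{\la^*}^\circ$ with $M_\la^\circ$, and (A3) says exactly that this pairing is nondegenerate. Both $M_\la^\circ$ and this property are preserved by $\Psi_i$, by Section \ref{sub:va}.

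Choose a nonprincipal ultrafilter on the set of indices $i$. The ultrapower $\mathbb{F}$ of $\C$ is algebraically closed, has characteristic zero, and has the cardinality of the continuum. So it is isomorphic to $\C$. The element $k=(k_i)\in\mathbb{F}$ is transcendental over $\Q$.

For each $\la$ and $\Delta$, let $A^\la_\Delta$ be the ultraproduct of the weight $\Delta$ subspaces of the $A_i^\la$. Let $A=\bigoplus_{\la,\Delta}A^\la_\Delta$. For given heights and weights, each product and each instance of the Borcherds identity involves a number of terms which is bounded independently of $i$, by (A2). So by {\L}o\'s's theorem $A$ is a conformal vertex algebra over $\mathbb{F}$, and it satisfies (A1), (A2) and (A3) at level $k$. The commutant $\widetilde V$ of the currents is the graded ultraproduct of the $\widetilde V_i$. In particular
\begin{equation}\label{eq:dim}
\dim\widetilde V_\Delta\leq\dim W^k(\g,f)_\Delta\qquad\text{for all }\Delta.
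\end{equation}

By \eqref{eq:proj} an ideal of $A$ is proper exactly when $\ev{\cdot}$ vanishes on it. So $A$ has a largest proper ideal, and by (A3) this ideal meets each $R^\la$ trivially. Theorem \ref{thm:generic} applies to the simple quotient. Since $2x$ determines the orbit of $f$, it shows that a graded quotient of $\widetilde V$ contains $W^k(\g,f)$. By \eqref{eq:dim} we conclude that $\widetilde V\cong W^k(\g,f)$.

Thus $\widetilde V$ contains finitely many homogeneous vectors which satisfy the operator products of the generators of $W^k(\g,f)$. These are finitely many equations, with coefficients polynomial in $k$. By {\L}o\'s's theorem they hold in $\widetilde V_i$, at level $k_i$, for some $i$. We obtain a graded homomorphism
\[
W^{k_i}(\g,f)\to\widetilde V_i.
\]
Its image has $W_i$ as a quotient, and $\widetilde V_i$ has the same character as $W_i$. Hence $\widetilde V_i\cong W_i$. Taking integer weight parts gives $V_i\cong(W_i)_\Z$, a contradiction.
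\end{proof}

There are finitely many nilpotent orbits, and $\mathbb{O}_u$ is principal for all but finitely many $u$. So the proposition covers all but finitely many of the nonprincipal exceptional $W$-algebras of $\g$. For principal $f$ it covers those with $p$ large.

The Feigin-Frenkel isomorphism \cite{FF,AFO} identifies the principal $W$-algebra of $\g$ at $k+h^\vee=p/u$ with that of the Langlands dual Lie algebra at shifted level $u/r^\vee p$. The numerator of this fraction is at least $u/r^\vee$. So the proposition, applied to the dual, covers the principal algebras with $u$ large. Only finitely many pairs $(p,u)$ remain.\qed

\subsection{Proof of Theorem \ref{thm:main}(2)}

Let $\g$ be simply laced, with Coxeter number $h$. Let $W$ be the principal exceptional $W$-algebra at $k+h=p/u$, so that $p,u\geq h$. By the Feigin-Frenkel isomorphism we may assume $p>u$. The level $l=-h+u/(p-u)$ is then admissible. By \cite{ACL}, the algebra
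\[
B=L_l(\g)\otimes L_1(\g)
\]
is a finite conformal extension of $W\otimes L_{l+1}(\g)$, and $W$ is the commutant of the diagonal currents. If $l=0$, then $W=\C$ and there is nothing to prove. We assume $l\neq0$.

Let $\Psi:W\text{-mod}\to V\text{-mod}$ preserve characters, and let $B'$ be the transport of $B$. This is a simple conformal extension of $V\otimes L_{l+1}(\g)$, in which $V$ is the commutant of the currents. It is isomorphic to $B$ as a graded $\g$-module. In particular it has nonnegative weights, $B'_0=\C\vac$, and $B'_1\cong\g\oplus\g$.

The space $\Hom_\g(\Lambda^2\g,\g)$ is one dimensional. So the Lie algebra $B'_1$ has the form $\g\otimes K$, for a two dimensional unital commutative algebra $K$, and the given currents are $\g\otimes1$. The level is an invariant form
\[
(y\otimes a,\,y'\otimes b)=(y,y')\,\tau(ab),\qquad\tau\in K^*,\quad\tau(1)=l+1.
\]
The $\g$-map $L_1:B'_1\to B'_0$ is zero, so $B'$ has a nonzero invariant form \cite{Li}. This form is nondegenerate because $B'$ is simple. Hence $\tau(ab)$ is nondegenerate on $K$.

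Let $\theta$ be the highest root, with root vectors normalised by $(e_\theta,e_{-\theta})=1$. For $a,b\in K$ put
\[
v_{ab}=(e_\theta\otimes a)_{-1}(e_\theta\otimes b)_{-1}\vac\in B'_2.
\]
The affine commutation relations give
\begin{equation}\label{eq:gram}
(e_{-\theta}\otimes c)_1(e_{-\theta}\otimes d)_1\,v_{ab}
=\big(\tau(ac)\tau(bd)+\tau(ad)\tau(bc)-2\tau(abcd)\big)\vac.
\end{equation}
The subspace of $B_2$ of $\h$-weight $2\theta$ has dimension at most $2$, since $(e_\theta)_{-1}^2\vac=0$ in $L_1(\g)$. The same bound holds in $B'$. So the bilinear form \eqref{eq:gram} on the three dimensional space $S^2K$ is degenerate.

If $K=\C[\epsilon]/(\epsilon^2)$, then $\tau(\epsilon)\neq0$, and the determinant of \eqref{eq:gram} in the monomial basis is $-4\tau(\epsilon)^6\neq0$. So $K=\C\times\C$. Let $l_1,l_2$ be the levels of the two factors. They are nonzero and their sum is $l+1$. The form \eqref{eq:gram} is now diagonal, with entries
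\[
2l_1(l_1-1),\qquad l_1l_2,\qquad2l_2(l_2-1).
\]
Hence $\{l_1,l_2\}=\{l,1\}$, and there is a graded homomorphism
\[
V^l(\g)\otimes V^1(\g)\to B'
\]
which sends the diagonal currents to the given ones. Its image has $B$ as a quotient, and $B'$ has the same character as $B$. So $B'\cong B$, compatibly with the currents. Taking commutants gives $V\cong W$.\qed

\end{document}
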